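# Irreducibility of the Garnier systems and a conjecture of Mazzocco

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Mazzocco's conjecture that a solution of a Garnier system with irreducible monodromy and no scalar local monodromy is either algebraic or non-classical. For every number N ≥ 2 of variables and all exponents, we show that the Galois groupoid is the full symplectic groupoid. We also determine when transcendental non-dihedral solutions of a given system are algebraically independent.

## 1. Introduction

Fix N ≥ 2, n = N+3 and θ ∈ ℂⁿ. The Garnier system governs the isomonodromic deformations of traceless rank two logarithmic connections on ℙ¹ with poles t₁,…,t_N, 0, 1, ∞ and residue eigenvalues ±θ_j/2. The case N = 1 is Painlevé VI.

Call a solution *nondegenerate* if its monodromy is irreducible and no local monodromy is ±I. The other solutions reduce to Lauricella functions or to smaller Garnier systems [Maz]. Call a nondegenerate solution *dihedral* if its monodromy is conjugate into the group of diagonal and antidiagonal matrices.

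Following Umemura and Mazzocco, a function of one variable is *classical* if it is built from rational functions by algebraic operations, quadratures, linear differential equations, substitution into abelian functions, and algebraic differential equations of first order. A function of several variables is classical if it is so in each variable. Mazzocco [Maz, §1] conjectured that **every nondegenerate solution is algebraic or non-classical**. She also expected the generic solution to become more transcendental as N grows.

### Previous results

For N = 1 the conjecture is [Maz, Theorem 7]; see also Watanabe [W]. Galois groupoids were computed for Painlevé I by Casale [C2], for Painlevé VI by Cantat–Loray [CL], and for all Painlevé equations with very general parameters by Casale–Davy [CD]. Algebraic independence of Painlevé transcendents is known for generic parameters [NP, Na]; for recent work on Painlevé II see [EN]. All these equations have order two.

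For N ≥ 2, algebraic solutions correspond to finite braid orbits [Cou], which are now classified; see [LLL, BM]. Irreducibility of the other solutions is recorded as an expectation in [DL]. There are density theorems for braid orbits in character varieties [GT, CoL, BFM]. These do not by themselves give transcendence of solutions, because the Riemann–Hilbert map is not algebraic.

### New results

Let σ be a germ of solution at any point t⁰. Let L_i be the line through t⁰ on which only t_i varies. Put K = ℂ(t_i), and let d be the transcendence degree of σ|L_i over K. We call σ|L_i *minimal* if its transcendence degree over every differential field extension of K is 0 or d.

**Theorem A.** *Let σ be nondegenerate and not algebraic. There is an i such that:*

1. *d ≥ 2 and σ|L_i is minimal;*
2. *σ|L_i still has transcendence degree d over the top of any tower of differential fields K = F₀ ⊂ … ⊂ F_r in which each step is strongly normal or has transcendence degree less than d.*

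*If σ is not dihedral, this holds for every i, and d = 2N.*

Classical functions lie in towers whose steps are strongly normal or of transcendence degree at most one [U]. So **Mazzocco's conjecture holds**. Moreover, a non-dihedral σ as in Theorem A cannot be obtained even if Painlevé equations and Garnier systems in fewer variables are added to the classical operations.

The *Galois groupoid* [Mal], in its transverse form, consists of the jets of maps between spaces of initial conditions that preserve all rational first integrals of the system prolonged to frame bundles (cf. [CD]).

**Theorem B.** *For all N ≥ 2 and all θ, the Galois groupoid of the Garnier system, and of its restriction to any line L_i, consists of all symplectic jets.*

Thus the exceptional Picard case of Painlevé VI has no analogue for N ≥ 2.

**Theorem C.** *Let σ₁,…,σ_m be nondegenerate, non-algebraic, non-dihedral germs at t⁰ of solutions of Garnier systems in N variables, restricted to a line L_i.*

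1. *If they are pairwise algebraically independent over K, then trdeg_K K(σ₁,…,σ_m) = 2Nm.*
2. *Suppose their exponent vectors all lie in ℤⁿ or all lie outside ℤⁿ, as happens for solutions of a single system. If their monodromies are pairwise non-conjugate in PSL₂(ℂ), then trdeg_K K(σ₁,…,σ_m) = 2Nm.*

The monodromy condition is necessary, since solutions with the same projective monodromy are related by Schlesinger transformations.

### Method

We follow the scheme of Casale [C1]: take the Zariski closure of the dynamics in jet spaces, identify it by classifying Lie algebras of vector fields, and read off the transcendence of solutions. In [C1] the transversal has dimension one and the classification is Lie's. Here it has dimension 2N, and we need the Hamiltonian case of Cartan's classification.

Using nonlinear monodromy for this purpose goes back to [CL]. Passing from Dehn twists to twist flows comes from [GX]. Our main tool, Lemma 2, shows that on jets a Dehn twist produces two Hamiltonians, u and u², and that this holds in the algebraic structure of the differential equation.

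## 2. Preliminaries

A *general* point means a point outside countably many proper closed analytic subsets.

### 2.1. Moduli spaces

Let T be the space of configurations (t₁,…,t_N). Let R = R(θ) be the space of conjugacy classes of irreducible tuples in SL₂(ℂ) with

M₁⋯M_n = I,  m_j := tr M_j = 2cos πθ_j,  M_j ≠ ±I.

Let X → T be the moduli space of connections with exponents θ and monodromy in R. It is a Zariski open subset of the moduli space of Inaba–Iwasaki–Saito. We use the following facts [IIS, Theorems 1.1–1.5 and §1.4].

- R is smooth and irreducible of dimension 2N, with a natural symplectic form ω.
- X → T is smooth and quasi-projective. Each monodromy map X_t → R is biholomorphic and pulls ω back to an algebraic form.
- The Garnier system is an algebraic flat connection on X → T, whose horizontal sections are those of constant monodromy.

Hence all paths in T lift, and the holonomy is the symplectic action on R of the pure mapping class group Γ = π₁(T). The manifold R has two algebraic structures: the *Betti* structure given by traces, and the *de Rham* structure of X_{t⁰}.

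We regard a solution as a horizontal section of X. Its coordinates and the usual Garnier coordinates are algebraic over each other [IKSY, Ch. 3]. It is algebraic if and only if its monodromy has finite Γ-orbit [Cou].

We allow any standard system of generating loops, with the punctures in any order. Cyclic permutations give such systems. So do braid moves, which shift one generator unchanged and conjugate those it passes by it or its inverse.

### 2.2. Twists

Let γ be a simple closed curve with monodromy G = M₁⋯M_k. Put f_γ = tr G, and write G⁰ for the traceless part of G. The Dehn twist τ_γ conjugates M₁,…,M_k by G and fixes the other generators. Let ξ_γ be the complete vector field on R whose flow conjugates M₁,…,M_k by exp(sG⁰).

Write H_h for the Hamiltonian field of h. By Goldman's formula [G, GX], we can scale ω so that H_{f_γ} = −2π²ξ_γ for all γ.

Where f_γ ≠ ±2, write locally f_γ = 2cos πu with u = u_γ. Then H_u = πξ_γ/sin πu. Its flow Ψ_s conjugates M₁,…,M_k by diag(e^{iπs}, e^{−iπs}) in an eigenbasis of G. Therefore

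$$\Psi_1=\mathrm{id},\qquad \tau_\gamma(p)=\Psi_{u(p)}(p).\tag{1}$$

Along a flow line, all traces are Laurent polynomials in e^{2πis}.

Let 𝒮_i be the set of curves bounding a disc that contains t_i and exactly one other puncture. It is Γ-invariant. For γ ∈ 𝒮_i, the twist τ_γ is the holonomy of a loop in L_i. When i is fixed we write 𝒮 and L.

We call γ *active* on a subvariety W if f_γ is nonconstant on W.

### 2.3. Hulls

A *jet bundle* over a smooth variety means the bundle of k-frames, the bundle of k-jets of submanifolds of a fixed dimension, or the product of one of these with ℙ¹. We allow k = 0. Vector fields and isomorphisms prolong to jet bundles, acting trivially on ℙ¹.

Let V ⊂ X|L be the Zariski closure of a solution σ along L. It is invariant under the connection. Since paths lift, V → L is analytically locally trivial, and π₁(L) permutes the components of its fibre over t⁰ transitively. Call any such component a *hull* of σ. It is de Rham algebraic, has dimension trdeg_K K(σ), and is invariant under a finite-index subgroup of π₁(L). After a finite étale cover of L, which affects none of our arguments, V has irreducible fibres.

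The same definition and properties apply to tuples of solutions. They also apply to a horizontal point η of a relative jet bundle, with coordinates in any differential field extension of K. If η lies over algebraically independent solutions with hulls W₁,…,W_m, then its hull dominates W₁×⋯×W_m.

## 3. Dehn twists on jets

**Lemma 1.** *Let f be a nonconstant holomorphic function on a smooth irreducible quasi-projective variety. Then f⁻¹((−2,2)) lies in no proper closed analytic subset.*

*Proof.* If f omitted [−2,2], the root λ of λ+λ⁻¹ = f with |λ| < 1 would be bounded and holomorphic. It would extend to a smooth compactification, so it would be constant. Since f is open, it therefore takes a value in (−2,2), say at p.

Given a proper analytic subset, choose a disc through p that is not contained in it and on which f is nonconstant. The disc meets the subset discretely, and meets f⁻¹((−2,2)) in a set containing an arc. ∎

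**Lemma 2.** *Let W_j ⊂ R(θ^{(j)}), for 1 ≤ j ≤ m, be irreducible closed subvarieties, Betti or de Rham. Suppose that γ is active on each, and that each is invariant under τ_γ^q for some q ≥ 1. Write u_j for u_γ on the j-th factor.*

1. *The field ξ_γ is tangent to each W_j.*
2. *Let E be a jet bundle over ∏W_j^{reg}. Let Y ⊂ E be an irreducible closed subvariety that dominates the base and is invariant under τ_γ^q. Then, for all local branches, the prolongations of*

$$H_{u_1},\ \dots,\ H_{u_m},\qquad H_{u_1^2+\cdots+u_m^2}$$

*are tangent to Y.*

*Proof.* We use one principle repeatedly. If u is a submersion to ℂ^m near a point where it is real, and D is dense in ℝ^m, then a holomorphic germ vanishing on u⁻¹(D) is zero.

(1) By Lemma 1 there is a smooth point of W_j where u_j is real and du_j ≠ 0. Let p be a nearby point with u_j(p) real and irrational. By (1), the closure of its τ_γ^q-orbit contains the circle Ψ_ℝ(p). So ξ_γ is tangent to W_j at p. The principle and analytic continuation give tangency everywhere.

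(2) Put u = (u₁,…,u_m). Use the branches 0 < Re u_j < 1 on the invariant open set where no trace f_γ lies in (−∞,−2] ∪ [2,∞). For s ∈ ℂ^m, let Ψ_s denote the product of the flows, and also its prolongation. By Lemma 1 and generic smoothness, Y has a smooth point y₀ at which u is real and submersive.

For c ∈ ℂ, define N_c on each fibre E_p as the action of the jet at p of

z ↦ Ψ_{c(u(z)−u(p))}(z).

This map fixes p, and its jet is polynomial in c. The N_c form a holomorphic flow on E. With hats denoting prolongation, its generator is

$$\nu=\tfrac12\widehat H_{u_1^2+\cdots+u_m^2}-\sum_j u_j\,\widehat H_{u_j}.$$

By (1), for every integer l,

$$\tau_\gamma^{\,l}=\Psi_{l\,u(p)}\circ N_l\quad\text{on }E_p.\tag{2}$$

If u(p) ∈ ℚ^m, then (2) shows that N_c preserves the algebraic set Y ∩ E_p for infinitely many integers c, hence for all c. By the principle, ν is tangent to Y near y₀. As Y is closed, N_c(y) ∈ Y for all y ∈ Y near y₀ and all c ∈ ℂ.

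Let such a point y lie over p. Then (2) gives Ψ_{lq·u(p)}(y) ∈ Y for all integers l. If 1, u₁(p),…,u_m(p) are real and linearly independent over ℚ, Kronecker's theorem gives Ψ_s(y) ∈ Y for all s ∈ ℝ^m. By the principle, each Ĥ_{u_j} is tangent to Y near y₀. Together with ν, this gives all the stated fields.

Finally, the smooth points of Y where no trace f_γ equals ±2 form a connected set. A change of branch u_j ↦ ±u_j+2k preserves the linear span of our fields. So tangency propagates. ∎

## 4. Invariant subvarieties

For the Betti structure, part 2 below is in the spirit of [GT, CoL]. We need it for both structures.

**Proposition 3.** *Let W ⊂ R be an irreducible closed subvariety, Betti or de Rham, invariant under a positive power of τ_α for each α ∈ 𝒮. Suppose γ ∈ 𝒮 is active on W.*

1. *There is a finite set Σ ⊂ 𝒮 of active curves, containing γ, with ξ_γ f_α ≢ 0 on W for all α ∈ Σ∖{γ}. At a general point, W is symplectic and the ξ_α, α ∈ Σ, span its tangent space.*
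2. *Either W = R, or every point of W is dihedral.*

*Proof.* By Lemma 2, the flow of every active curve in 𝒮 preserves W. Choose generators with M₁ around the moving puncture and with G = M₁M₂ the monodromy of γ.

A reducible pair with given traces has only finitely many possible product traces. So at a general point p ∈ W the pair M₁, M₂ is irreducible. Near p in R, choose holomorphic representatives with

$$G=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\qquad M_j=\begin{pmatrix}a_j&b_j\\c_j&d_j\end{pmatrix},\qquad b_1=1.$$

Then c₁ ≠ 0. The equations a₁+d₁ = m₁ and λd₁+λ⁻¹a₁ = m₂ show that M₁ and M₂ depend only on λ. For j ≥ 3, along the flow of γ and with ζ = e^{2πis},

$$\operatorname{tr}(M_1M_j)=a_1a_j+d_1d_j+\zeta\, b_1c_j+\zeta^{-1}c_1b_j.\tag{3}$$

Let α_{j,k} ∈ 𝒮 be the curve with monodromy G^kM₁G^{−k}M_j. Its trace is (3) at ζ = λ^{2k}. If M_j is not identically diagonal on W, this trace varies along the flow of γ. In particular α_{j,k} is active.

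By a Vandermonde argument, the span in T_p^*R of df_γ and the df_{α_{j,k}}, k = 0,1,2, contains

$$d\lambda,\quad db_j,\quad dc_j,\quad (a_1-d_1)\,da_j,\quad (a_j-d_j)\,da_j.\tag{4}$$

The last form comes from differentiating det M_j = 1.

**Part 1.** Let Σ consist of γ and the α_{j,k} with k = 0,1,2 and M_j not identically diagonal. On W, the functions λ and b_j, c_j for these j determine the tuple up to finitely many choices. So the df_α, α ∈ Σ, span T_p^*W.

The ξ_α are tangent to W. A vector in the kernel of ω|T_pW is therefore killed by all these df_α, so it is zero. Hence W is symplectic at p, and the ξ_α span T_pW.

**Part 2.** We first prove a claim.

*Claim. Suppose that for some j ≥ 3, identically on W, either (i) M_j is diagonal, or (ii) M₁, M₂, M_j are antidiagonal. Then W is dihedral.*

Move M_j to position 3. This conjugates some generators by a diagonal or antidiagonal matrix, which is harmless. Let M_l, l ≥ 4, be any non-diagonal generator. One exists because λ is nonconstant. Move it to position n.

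The curve with monodromy B = M_nM₁ is active, so M₁ and M_n do not commute at p. Its flow fixes M₂ and M₃, and moves M₁ along a nonconstant curve M₁(s). Both tr M₁(s) and tr(BM₁(s)) are constant.

In case (i), M₁(s)M₂ commutes with the nonscalar diagonal matrix M₃, because this commutation holds on all of W. So M₁(s)M₂ = diag(μ, μ⁻¹) with μ nonconstant. Since tr M₁(s) = μd₂+μ⁻¹a₂ is constant, a₂ = d₂ = 0. Thus M₂ and M₁(s) are antidiagonal.

In case (ii), M₂M₃ is diagonal. It is nonscalar at p, because the flow of γ moves M₂ and fixes M₃. The identities tr M₁ = tr(M₁M₂M₃) = 0 hold on W, so again M₁(s) is antidiagonal.

In both cases M₁(s) has off-diagonal entries b(s) and −1/b(s), with b nonconstant. Since tr(BM₁(s)) = B₂₁b − B₁₂/b is constant, B is diagonal. So M_n = BM₁⁻¹ is antidiagonal. Hence p is dihedral. The dihedral locus is closed in R, and the claim follows.

Now suppose W is not dihedral. Then no M_j is identically diagonal, so all α_{j,k} are active. If the forms (4), taken for all j ≥ 3, span T_p^*R, then the tangent fields ξ_α span T_pR, and W = R. There are three cases.

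- If (m₁,m₂) ≠ (0,0), then a₁ ≠ d₁ at p, since otherwise 2m₂ = m₁f_γ on W. So the forms span.
- If m₁ = m₂ = 0 but some m_j ≠ 0, replace γ by α_{j,0} and use the first case.
- If all traces m_j vanish, then M₁ and M₂ are antidiagonal. By the claim, a_j ≠ d_j at p for all j ≥ 3. So the forms span. ∎

We record a fact about R itself. General elements M₁,…,M_{n−2} of the prescribed nonscalar conjugacy classes extend to a point of R. Indeed their product has general trace, and a matrix of general trace is a product of two nonscalar matrices with any prescribed traces. Since n ≥ 5:

> (∗) At a general point of R, any three generators form a general triple in their conjugacy classes.

In particular, every curve of every 𝒮_i is active on R.

**Proposition 4.** *Let σ be nondegenerate and not algebraic. For some i, each hull of σ|L_i has an active curve in 𝒮_i. If σ is not dihedral, its hull is R for every i.*

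*Proof.* The monodromy ρ of σ has infinite Γ-orbit. Let W be a component through ρ of the Betti closure of this orbit. It has positive dimension and is invariant under a finite-index subgroup of Γ.

The traces of increasing products of at most three generators generate the Betti coordinate ring, and these products are simple curves. So some simple curve δ, with monodromy M₁⋯M_k, is active on W.

Diagonalize this monodromy at a general point. Both ⟨M₁,…,M_k⟩ and ⟨M_{k+1},…,M_n⟩ are irreducible, since otherwise f_δ would lie in a finite set. Each list has diagonal product, so each contains at least two non-diagonal matrices.

Only three punctures are fixed. So one of these four matrices, say M_l, belongs to a moving puncture t_i. Say b_l ≠ 0; the case c_l ≠ 0 is symmetric. By irreducibility, some M_r in the other list has c_r ≠ 0. As in (3), tr(M_lM_r) varies along the flow of δ, which preserves W by Lemma 2. So some γ ∈ 𝒮_i is active on W.

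If ρ is not dihedral, Proposition 3 gives W = R, and then such a γ exists for every i.

Proposition 3 gives α ∈ 𝒮_i with ξ_γf_α ≢ 0 on W. All traces on Γρ lie in one finitely generated field, which contains only finitely many elements of 2cos πℚ. Since Γρ ∩ W is Betti dense in W, it contains a point with ξ_γf_α ≠ 0 and f_γ ∉ 2cos πℚ. Translating the curves by Γ, we may assume that this point is ρ.

By (1), f_α(τ_γ^kρ) is a nonconstant Laurent polynomial in e^{2πiku}, where u = u_γ(ρ) ∉ ℚ. So f_α takes infinitely many values on the π₁(L_i)-orbit of ρ, and α is active on some hull. The hulls are permuted transitively, so each has an active curve in 𝒮_i. For the last assertion, apply Proposition 3 to a hull containing ρ. ∎

## 5. The Galois groupoid

### 5.1. Branching of the functions u_γ

Let M₁ surround the moving puncture. For j ≥ 2, let γ_j ∈ 𝒮 have monodromy M₁M_j. From now on we abbreviate f_{γ_j}, ξ_{γ_j}, u_{γ_j} and H_{u_{γ_j}} to f_j, ξ_j, u_j and H_j.

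For 2 ≤ j < l, put

x = f_j,  y = f_l,  z = tr M_jM_l,  w = tr M₁M_jM_l,  (a,b,c) = (m_j,m₁,m_l).

We can move M_j to position 2 and M_l to position n. Then M_l, M₁, M_j are cyclically consecutive, so both ξ_j and ξ_l preserve w. Fricke's relation is x²+y²+z²+xyz = Ax+By+Cz+D, where

$$A=ab+cw,\quad B=bc+aw,\quad C=ac+bw,\quad D=4-a^2-b^2-c^2-w^2-abcw.\tag{5}$$

Triples modulo conjugation form a threefold with coordinates x, y, z, w, and z is algebraic over x, y, w. So (∗) shows that x, y, w are independent functions on R.

With G = M₁M_j, we have ξ_jy = tr([G,M₁]M_l) = z − tr(M_lM₁M_jM₁⁻¹). The identity tr PQ + tr PQ⁻¹ = tr P tr Q shows that the last trace is C − xy − z. Hence

$$\xi_jy=2z+xy-C=-\xi_lx,\tag{6}$$

$$(\xi_jy)^2=\Delta(x,y):=(xy-C)^2-4(x^2+y^2-Ax-By-D).\tag{7}$$

**Lemma 5.** *Let j ≠ l. Restrict a germ of u_l to the H_j-flow line through a general point of R, and continue it analytically in the time s ∈ ℂ. The set ℬ_l of its values at branch points is ℤ, unless m₁ and m_l both lie in {±2}. In that case ℬ_l is a coset of 2ℤ.*

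*Proof.* The two orders are symmetric, so take j < l. By (3) and (∗), along the line we have y = P+βζ+β′ζ⁻¹ with ββ′ ≠ 0. This is a proper map ℂ* → ℂ of degree two. So every path in the u_l-plane lifts to the s-plane, and u_l can be continued towards any integer k.

Put ε = (−1)^k. The endpoint is a root of y = 2ε. It is a branch point exactly when the root is simple, which by (7) means Δ(x,2ε) ≠ 0. There are no other branch points. Now

Δ(x,2ε) = 4(b−εc)(a−εw)x + C² + 8εB + 4D − 16.

When b = εc, this equals (b²−4)(a−εw)². Since x and w are independent, it vanishes identically exactly when b = εc = ±2. That holds for at most one ε. ∎

### 5.2. The Lie algebra

Let W and Σ be as in Proposition 3, and let p ∈ W be general. Let 𝔭 be the Lie algebra of germs on W at p generated under the Poisson bracket by the constants and by u_α, u_α² for α ∈ Σ. Let 𝔮 be the Lie ideal of 𝔭 generated by the constants and the u_α. Write S^k = Sym^k T_p^*W. The leading terms at p of elements of 𝔭 form a graded Lie subalgebra gr 𝔭 of ⊕S^k.

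**Proposition 6.** *The algebra gr 𝔭 contains S¹ and S² ≅ 𝔰𝔭(T_pW). If W = R, every finite jet of a function at p is the jet of an element of 𝔮.*

*Proof.* The forms ℓ_α = du_α(p) span S¹, and gr 𝔭 contains each ℓ_α and ℓ_α². For α ≠ γ we have {ℓ_γ,ℓ_α} ≠ 0, so the bracket {ℓ_γ²,ℓ_α²} gives ℓ_γℓ_α. Next,

{ℓ_γℓ_α, ℓ_β²} = 2{ℓ_γ,ℓ_β}ℓ_αℓ_β + 2{ℓ_α,ℓ_β}ℓ_γℓ_β

gives every ℓ_αℓ_β. So S² ⊂ gr 𝔭.

Let W = R. Then Σ contains γ = γ₂ and γ₃. Put h = u₂ − u₂(p). The element

{h²,{h²,{h²,u₃}}} = ±8h³·H₂³(u₃)

of 𝔭 vanishes to order at least three at p. It is nonzero, since by Lemma 5 the function u₃ is not polynomial in s along a general flow line.

Bracketing its leading term with S¹ repeatedly gives a nonzero element of S³. Each S^k is an irreducible S²-module, and {S³,S^k} is a nonzero subspace of S^{k+1}. So gr 𝔭 = ⊕S^k.

Finally gr 𝔮 contains S¹, hence also {S¹,S^{k+1}} = S^k for every k. ∎

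**Proof of Theorem B.** Let I be a rational first integral on the bundle of k-frames of the fibres of X|L. The closure of its graph is invariant. Apply Lemma 2, with m = 1, to the fibre of this graph over t⁰. It shows that the prolongation of H_h kills I for every h ∈ 𝔭.

The value of a prolonged field over p depends only on a finite jet at p. By Proposition 6, all local Hamiltonian fields therefore kill I over general points, and hence everywhere.

Their prolongations span the tangent spaces of the classes of frames related by symplectic jets. These classes are connected, so I is invariant under all symplectic jets. The holonomy transports this conclusion between fibres. Conversely, ω is algebraic and invariant, so the Galois groupoid preserves it. The statement over T follows by restricting first integrals to general lines. ∎

## 6. Proof of Theorem A

Choose i as in Proposition 4, and write σ for σ|L_i. Its hull W is generically symplectic, so d = dim W ≥ 2. In the non-dihedral case any i will do, and d = 2N.

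We work in a universal differential field. We use the standard fact that constants which are algebraically dependent over a differential field are algebraically dependent over its constants.

**Step 1. If F ⊃ K is an algebraically closed differential field and trdeg_F F(σ) = d, then every constant of F(σ)^{alg} lies in F.**

First let σ₁,…,σ_m be independent copies of σ over K^{alg}, and let c be a constant algebraic over K(σ₁,…,σ_m). The hull Y of (σ₁,…,σ_m,c) in (W^{reg})^m × ℙ¹ is generically finite over W^m.

By Lemma 2, the fields ξ_α, α ∈ Σ, acting on each factor separately, are tangent to Y. By Proposition 3 they span its general tangent space. They kill the coordinate on ℙ¹. So this coordinate is constant on Y, and c ∈ ℂ.

Now suppose that c ∈ F(σ)^{alg}∖F is a constant. It is algebraic over K(s,σ) for some finite tuple s from F. Take m > trdeg_K K(s) copies (σ_j,c_j) of (σ,c), independent over F. The c_j are algebraically independent over ℂ. Counting transcendence degrees shows that they are dependent over K(σ₁,…,σ_m). But that field has constants ℂ, a contradiction.

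**Step 2. No differential field F between K^{alg} and K(σ)^{alg} has 0 < trdeg_K F < d.**

Otherwise let Z be the locus of σ over F^{alg}. Its tangent space at σ is a horizontal point of a Grassmann bundle, algebraic over K(σ). The hull Y of this point is generically finite over W.

By Lemma 2, the prolongations of the H_h, h ∈ 𝔭, are tangent to Y. By Proposition 6, 𝔰𝔭(T_pW) then fixes each point of the finite fibre Y_p. It therefore preserves a nonzero proper subspace of T_pW, which is impossible.

**Step 3. Minimality.**

As in Jaoui [J], we use two theorems from model theory.

- [MP, Proposition 2.3]. Let tp(a/A) be stationary, non-algebraic and of finite U-rank. Suppose every b ∈ dcl(Aa) satisfies b ∈ acl(A) or a ∈ acl(Ab). Then either the type is almost internal to a non-locally-modular minimal type, or a is interalgebraic over A with a tuple of independent realizations of a locally modular minimal type over acl(A).
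- The Hrushovski–Sokolović dichotomy; see [PZ]. In differentially closed fields of characteristic zero, a non-locally-modular minimal type is non-orthogonal to the constants.

By Step 2, the first theorem applies to tp(σ/K^{alg}). By Step 1, this type is orthogonal to the constants, which excludes the first alternative. In the second alternative the tuple has length one, again by Step 2. So σ is minimal.

**Step 4. Towers.**

Suppose σ has transcendence degree d over F_j. If trdeg(F_{j+1}/F_j) < d, then σ is not algebraic over F_{j+1}. By minimality its transcendence degree remains d.

Suppose instead that F_{j+1} = F_j(y) is strongly normal. Take a copy y′ of y over F_j, independent from (σ,y), and put F = F_j(y′)^{alg}. Then trdeg_F F(σ) = d. Strong normality gives y ∈ F(c) for a tuple c of constants.

By Step 1, F and F(σ) have the same constants. So c has the same transcendence degree over both fields. Hence σ has transcendence degree d over F(c), and therefore over F_{j+1}. ∎

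## 7. Proof of Theorem C

All solutions in this section have hull R(θ) and are minimal.

### 7.1. Reduction to pairs

The next argument combines the jets of [PZ] with a comparison of growth rates, as in [C2].

**Proposition 7.** *Let σ₁ and σ₂ be algebraically independent over K. Let F ⊃ K be an algebraically closed differential field. Then σ₁ is algebraic over F, or has transcendence degree 2N over F(σ₂).*

*Proof.* Suppose neither holds. Let Z be the locus of (σ₁,σ₂) over F, defined over K(s) for a finite tuple s. Its tangent space P at (σ₁,σ₂) projects nontrivially to the first factor, and does not contain the tangent space of that factor.

The ideals of Z and of the point (σ₁,σ₂) are both stable under the derivation. So the k-jet of Z at this point is horizontal. Its hull Y_k dominates R(θ^{(1)}) × R(θ^{(2)}), and

$$\dim Y_k\le \operatorname{trdeg}_K K(s,\sigma_1,\sigma_2)\quad\text{for all }k.\tag{8}$$

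Take a general point of Y_k, lying over (p₁,p₂). The tangent plane of this jet, again denoted P, has the same two open properties.

Consider the germs h at p₁ on the first factor whose prolonged Hamiltonian fields are tangent to Y_k. By Lemma 2, this space contains the u_α and is stable under brackets with the u_α. It is also stable under brackets with the u_α², because the second factor's term in the quadratic Hamiltonian of Lemma 2 commutes with h. So it contains 𝔮, and by Proposition 6 it realizes every finite jet.

Choose h with h(p₁) = 0, dh|P ≠ 0 and H_h(p₁) ∉ P. For 1 ≤ r ≤ k, the Hamiltonian field h^rH_h gives a tangent vector to Y_k. Its normal component along the submanifold jet vanishes to order exactly r. These k vectors are therefore independent. So dim Y_k ≥ k, which contradicts (8) for large k. ∎

With σ₂ omitted, the same proof gives minimality in the non-dihedral case without the theorems quoted in Step 3.

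To prove Theorem C(1), suppose σ₁,…,σ_m is a smallest dependent subfamily. Then m ≥ 3. Put F = K(σ₃,…,σ_m)^{alg}. Every proper subfamily is independent, so σ₁ is not algebraic over F. By Proposition 7, it has transcendence degree 2N over F(σ₂). The family is then independent, a contradiction.

### 7.2. Dependent pairs

Let σ and σ′ be dependent, with exponents θ and θ′ both in ℤⁿ or both outside it. We show that their monodromies ρ and ρ′ are projectively conjugate. With part (1), this proves part (2).

By minimality, a hull Z ⊂ R × R′ of the pair through (ρ,ρ′) has dimension 2N and is generically finite over both factors. Primes denote objects on R′. Where both projections are étale, we regard all functions and fields as living on Z.

**Step 1. For each γ ∈ 𝒮, with u = u_γ and H = H_u, we have locally**

$$du\otimes H=du'\otimes H',\qquad u'=\kappa u+\mu,\qquad H=\kappa H',\tag{9}$$

**where κ ≠ 0 and μ are constants.**

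By Lemma 1, choose a point of Z at which u is real, both projections are étale with finite fibres, both traces differ from ±2, and du, du′ ≠ 0. Let e = (p,p′) be a nearby point with u(e) ∈ ℚ.

Some power of τ_γ preserves Z and fixes p. It permutes the finite fibre over p, so a further power τ_γ^l fixes e. Since H′(p′) ≠ 0, the stabilizer of p′ under Ψ′ is a proper algebraic subgroup of ℂ/ℤ ≅ ℂ*, hence finite. By (1), u′(e) ∈ ℚ.

Replace l by a multiple so that lu(e) and lu′(e) are integers. Near e on Z we then have

$$\tau_\gamma^{\,l}=\Psi_{l(u-u(e))}=\Psi'_{l(u'-u'(e))}.\tag{10}$$

Taking differentials gives du⊗H = du′⊗H′ at e. As in Lemma 2, this identity then holds on a neighbourhood. So u′ = g(u) for a holomorphic function g, and H = ġ(u)H′, where ġ is its derivative.

Comparing the small flow times in (10) gives ġ(u)(u−u(e)) = g(u)−g(u(e)). So g is affine. By analytic continuation, (9) holds near every general point of Z, with constants depending on the branches.

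**Step 2. We have f_j′ = ±f_j for j = 2,…,n.**

Work near a general point of Z, with constants κ_j, μ_j for γ_j. For j ≠ l, (9) gives

H_j′u_l′ = (κ_l/κ_j) H_ju_l.

Both Poisson brackets are antisymmetric, and they are nonzero by (7). So κ_j² = κ_l², and all κ_j have the same modulus |κ|.

The flows of H_j and H_j′ correspond up to a rescaling of time. Continuing u_l′ = κ_lu_l+μ_l along them gives

ℬ_l′ = κ_lℬ_l + μ_l.

In particular κ_l is rational. We now apply Lemma 5.

- If θ and θ′ lie in ℤⁿ, both sets are cosets of 2ℤ. So |κ| = 1.
- If neither lies in ℤⁿ, some ℬ_l equals ℤ, which gives |κ| ∈ {1,2}. Some ℬ_l′ also equals ℤ, which gives |κ| ∈ {1,1/2}. Again |κ| = 1.

Thus κ_l = ±1 and μ_l ∈ ℤ for all l, as required.

**Step 3. The projective monodromies agree.**

Change the signs of M₂′,…,M_n′ so that f_j′ = f_j for all j. The product of the M_j′ may become −I, which does not affect what follows. The first identity in (9) reads

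df_j ⊗ ξ_j /(4−f_j²) = df_j′ ⊗ ξ_j′ /(4−f_j′²).

It is unchanged by these sign changes. So ξ_j = ξ_j′.

Fix j < l and use the notation of §5.1. By (7), Δ(x,y) = Δ′(x,y) on Z. The flows of ξ_j and ξ_l fix w and w′, and they move (x,y) through an open set. So Δ and Δ′ agree as polynomials in x and y. This gives

(A,B,C,D) = (A′,B′,C′,D′),

and then (6) gives z = z′.

Differentiating A, B, C in (5) yields (a,b,c)dw = (a′,b′,c′)dw′, where dw and dw′ are nonzero. So either both triples vanish, or there is a constant ε ≠ 0 with

(a,b,c) = ε(a′,b′,c′),  dw′ = ε dw.

In the second case, comparing the w² terms in D = D′ gives ε = ±1. The equalities for A, B, C then give w′ = εw.

Any two nonzero traces among m₁,…,m_n occur in a common triple, so ε does not depend on the triple. Take ε = 1 if all traces vanish. Multiply every M_j′, including M₁′, by ε. Now all traces of generators, and of products of two generators, agree. Also w = w′ for every triple containing a nonzero trace.

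The traceless parts of the two tuples thus have the same Gram matrix for the trace form. By (∗), any three of them form a basis of 𝔰𝔩₂. So they differ by an element of O(𝔰𝔩₂) = ±Ad(SL₂). After conjugation, either M_j′ = M_j for all j, or M_j′ = M_j⁻¹ for all j.

In the second case, w − w′ = 2 tr(M₁⁰M_j⁰M_l⁰) ≠ 0 for every triple. So all traces vanish, and M_j⁻¹ = −M_j.

In both cases the tuples are projectively conjugate. This is a closed condition, and it holds at general points of Z. So it holds at (ρ,ρ′). ∎

## References

- [BFM] Y. Bouilly, G. Faraco, A. Maret, *Mapping class group orbit closures for Deroin–Tholozan representations*, arXiv:2411.10269.
- [BM] S. Bronstein, A. Maret, *Tykhyy's conjecture on finite mapping class group orbits*, arXiv:2409.04379.
- [C1] G. Casale, *Feuilletages singuliers de codimension un, groupoïde de Galois et intégrales premières*, Ann. Inst. Fourier 56 (2006).
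- [C2] G. Casale, *Le groupoïde de Galois de P₁ et son irréductibilité*, Comment. Math. Helv. 83 (2008).
- [CD] G. Casale, D. Davy, *Spécialisation du groupoïde de Galois d'un champ de vecteurs*, arXiv:2004.09122.
- [CL] S. Cantat, F. Loray, *Holomorphic dynamics, Painlevé VI equation and character varieties*, arXiv:0711.1579.
- [CoL] S. Coccia, D. Litt, *Density of integral points in the Betti moduli of quasi-projective varieties*, arXiv:2507.00167.
- [Cou] G. Cousin, *Algebraic isomonodromic deformations of logarithmic connections on the Riemann sphere and finite braid group orbits on character varieties*, Math. Ann. 367 (2017).
- [DL] K. Diarra, F. Loray, *Classification of algebraic solutions of irregular Garnier systems*, arXiv:1808.09190.
- [EN] C. Eagles, J. Nagloo, *On transformations in the second Painlevé family*, arXiv:2611.17179.
- [G] W. Goldman, *Invariant functions on Lie groups and Hamiltonian flows of surface group representations*, Invent. Math. 85 (1986).
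- [GT] A. S. Golsefidy, N. Tamam, *Closure of orbits of the pure mapping class groups in the character variety*, 2025.
- [GX] W. Goldman, E. Xia, *Ergodicity of mapping class group actions on SU(2)-character varieties*, in Geometry, Rigidity, and Group Actions, Chicago, 2011.
- [IIS] M. Inaba, K. Iwasaki, M.-H. Saito, *Moduli of stable parabolic connections, Riemann–Hilbert correspondence and geometry of Painlevé equation of type VI, Part I*, Publ. RIMS 42 (2006).
- [IKSY] K. Iwasaki, H. Kimura, S. Shimomura, M. Yoshida, *From Gauss to Painlevé*, Vieweg, 1991.
- [J] R. Jaoui, *Generic planar algebraic vector fields are strongly minimal and disintegrated*, Algebra Number Theory 15 (2021).
- [LLL] Y. H. J. Lam, A. Landesman, D. Litt, *Finite braid group orbits on SL₂-character varieties*, arXiv:2308.01376.
- [Mal] B. Malgrange, *Le groupoïde de Galois d'un feuilletage*, Monogr. Enseign. Math. 38 (2001).
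- [Maz] M. Mazzocco, *The geometry of the classical solutions of the Garnier systems*, IMRN (2002); arXiv:math/0106208.
- [MP] R. Moosa, A. Pillay, *Some model theory of fibrations and algebraic reductions*, Selecta Math. 20 (2014).
- [Na] J. Nagloo, *Algebraic independence of generic Painlevé transcendents: P_III and P_VI*, Bull. London Math. Soc. 52 (2020).
- [NP] J. Nagloo, A. Pillay, *On the algebraic independence of generic Painlevé transcendents*, Compos. Math. 150 (2014).
- [PZ] A. Pillay, M. Ziegler, *Jet spaces of varieties over differential and difference fields*, Selecta Math. 9 (2003).
- [U] H. Umemura, *Birational automorphism groups and differential equations*, Nagoya Math. J. 119 (1990).
- [W] H. Watanabe, *Birational canonical transformations and classical solutions of the sixth Painlevé equation*, Ann. Scuola Norm. Sup. Pisa 27 (1998).
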